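# The circular law for band matrices with arbitrary entries and any growing bandwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the circular law for periodic non-Hermitian band matrices whenever the bandwidth tends to infinity, assuming only that the i.i.d. entries have mean zero and variance one. This includes random signs, for which the problem was open. Again with no density or higher moments, we prove circular and elliptic laws for symmetric doubly stochastic variance profiles containing a band of width $\gg\log N$. This covers band matrices in every dimension.

## 1. Results

Write $\mu_X$ for the empirical eigenvalue distribution of an $N\times N$ matrix $X$. Fix a complex random variable $\xi$ with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and let $\xi_{ij}$ be independent copies. There are two standard periodic models.

* **Scalar band** ($2W+1\le N$). Set $X_{ij}=\xi_{ij}/\sqrt{2W+1}$ if $i,j$ are at cyclic distance at most $W$.
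* **Block band** ($W\mid N$, $3W\le N$). Set $X_{ij}=\xi_{ij}/\sqrt{3W}$ if $i,j$ lie in equal or cyclically adjacent blocks of length $W$.

All other entries are zero.

**Theorem A.** *In both models, if $W=W_N\to\infty$, then $\mu_X$ converges weakly in probability to the uniform law on the unit disc.*

The bandwidth condition is optimal. If $W$ is bounded and $\mathbb P(\xi=0)>0$, a positive fraction of the rows vanish.

For the second theorem, let $X_{ij}=\sqrt{S_{ij}}\,\xi_{ij}$. The pairs $(\xi_{ij},\xi_{ji})$, $i<j$, are copies of an exchangeable pair $(\xi,\tilde\xi)$, the $\xi_{ii}$ are copies of $\xi$, and all these are independent. Put $\rho=\mathbb E\xi\tilde\xi$. For fixed $\kappa,a\in(0,1)$, assume:

* **(ND)** Almost surely, $\mathbb P(|\xi-u|\ge\kappa\mid\tilde\xi)\ge\kappa$ for all $u\in\mathbb C$.
* **(S1)** $S$ is symmetric, its row sums are at most $1$, their average tends to $1$, and $\max S_{ij}\to0$.
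* **(S2)** $S_{ij}\ge a/w$ for $0<|i-j|\le w$, where $w\le N$ and $w/\log N\to\infty$.

Condition (ND) holds for some $\kappa$ whenever $\xi,\tilde\xi$ are independent, and also for signs with any correlation in $(-1,1)$. It implies $|\rho|<1$. Let $\mu_\rho$ be the uniform law on the ellipse $\{x+\rho\bar x:|x|\le1\}$, and set
$$u_X(z)=\frac1N\log|\det(X-z)|,\qquad U(z)=\int\log|z-\lambda|\,d\mu_\rho(\lambda).$$

**Theorem B.** *Under (ND), (S1) and (S2), $u_X(z)\to U(z)$ in probability for every $z\in\mathbb C$, and $\mu_X\to\mu_\rho$ weakly in probability.*

For example, take a profile on $(\mathbb Z/L)^d$ that satisfies (S1) and has $S_{xy}\ge cW^{-d}$ for $0<|x-y|_\infty\le W\le L/2$. Split the torus into boxes with sides between $\lfloor W/4\rfloor$ and twice that. List the sites box by box, with consecutive boxes adjacent. Then (S2) holds with $w=\lfloor W/4\rfloor^d$, provided $W^d\gg\log L$.

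### Previous work

Tao and Vu [TV2] proved the dense circular law under the second moment assumption. Sublinear polynomial bandwidths were reached by Jain, Jana, Luh and O'Rourke [JJLO] and by Tikhomirov [T]. Han [H1] located the outliers of general band and elliptic models, and identified the bulk law as a central problem. The strongest bulk results known to me are the following.

* Han [H2] proves Theorem A for entries with a bounded density and a $(2+\alpha)$-moment.
* Han and Song [HS] treat all doubly stochastic profiles with $\max S_{ij}\to0$, under a Dini condition on $\xi$ that excludes atoms. Their elliptic law assumes bounded densities.
* For laws with atoms, [H2, Theorem 2.8] treats the block model with real subgaussian entries and $W\gg\log N$. For scalar Bernoulli bands, the known results require polynomial bandwidth (see the discussion in [HS, §1]).

Han [H2, §2.3] lists as open both the scalar Bernoulli band at optimal bandwidth and the Bernoulli block band at sublogarithmic bandwidth. Theorem A settles both, for every entry law.

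Some geometric hypothesis is needed in Theorem B: [HS] constructs doubly stochastic profiles for which the circular law fails when $\xi$ has an atom at zero. I do not treat arbitrary symmetric profiles, and I do not remove the logarithm in dimensions $d\ge2$.

### Method and credit

For Theorem B, we first find a nearly full minor of the correct magnitude whose missing rows and columns are evenly spread. This uses an imaginary gauge transformation, as in Hatano and Nelson [HN], and Gurvits's capacity inequality [G]. We then insert the missing rows and columns by pivoting on unrevealed entries. Growing minors in this way is inspired by [TV3] and [SSS].

For Theorem A, we glue short chains over all scales. Calibration on short chains and the use of all boundary minors also appear in [H2]. The difficulty is to make the failure probabilities summable over scales. We prove the required anti-concentration at one very large spectral parameter, in the spirit of Guivarc'h's regularity theorem [Gu]. A linear independence argument then transfers it to most $z$.

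## 2. Preliminaries

"Whp" means with probability tending to one, and $\mathbb D$ is an arbitrary fixed disc centred at $0$. We have $\int_{\mathbb D}\log^2|z-\lambda|\,dz\le C_{\mathbb D}(1+|\lambda|^2)$ and $\sum|\lambda_i(X)|^2\le\|X\|_{\rm HS}^2$. Hence
$$\int_{\mathbb D}u_X^2\,dz\le C_{\mathbb D}\,(1+\|X\|_{\rm HS}^2/N).\tag{1}$$
So convergence $u_X\to U$ in measure with respect to $\mathbb P\otimes dz$ on $\mathbb D$ implies convergence in $L^1$. Since $2\pi\mu_X$ is the Laplacian of $u_X$, this convergence for every $\mathbb D$ implies $\mu_X\to\mu_\rho$.

For $\eta\in(0,1)$, define
$$\Phi_K(B)=\tfrac12\sum_x\log\bigl(1+\min(x,K)^2/\eta^2\bigr),\qquad \Phi=\Phi_\infty,$$
where $x$ runs over the singular values of $B$. Then
$$0\le\Phi(B)-\Phi_K(B)\le\|B\|_{\rm HS}^2/K^2.\tag{2}$$
By interlacing, both functions decrease on passing to submatrices. Changing or deleting one row and one column changes $\Phi_K$ by at most $\log(1+K^2/\eta^2)$. Thus, if $B$ has size at most $N$ and independent pairs $(B_{ij},B_{ji})_{i\le j}$, McDiarmid's inequality gives
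$$\mathbb P(|\Phi_K(B)-\mathbb E\Phi_K(B)|\ge\varepsilon N)\le2e^{-c(K,\eta,\varepsilon)N}.\tag{3}$$

**Lemma 1.** *Under (S1), the singular value distribution of $X-z$ converges weakly in probability to a compactly supported law $\nu_z$ with $\int\log x\,d\nu_z=U(z)$. Also, $(u_X(z)-U(z))_+\to0$ in probability.*

*Proof.* This is the standard moment argument. Truncation, centring and the Hoffman–Wielandt inequality reduce the convergence to the case of bounded entries.

Expand the expected normalized trace of a word in $X,X^*$ over closed walks. Only walks that use each of their undirected edges at least twice contribute. Summing along a spanning tree shows that walks other than doubly traversed trees contribute $O(\max S_{ij}^{1/2})$. By (S1), removing leaves one at a time, each doubly traversed tree has total variance weight $1+o(1)$. Each of its edges carries a factor $1$, $\rho$ or $\bar\rho$, according as its letters are $\{X,X^*\}$, $\{X,X\}$ or $\{X^*,X^*\}$.

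These are the $*$-moments of an elliptic element, whose Brown measure is $\mu_\rho$ ([BL]; complex $\rho$ follows by rotation). This identifies $\nu_z$ and its logarithmic integral. Concentration as in (3) gives convergence in probability.

For the last claim, use $\log x\le\frac12\log(\eta^2+\min(x,K)^2)+x^2/K^2$. Let $N\to\infty$, then $K\to\infty$, then $\eta\to0$. ∎

Until the end of Section 3, constants $c,C$ depend only on $\kappa,a$ unless stated otherwise. Given all other rows, the entries of one row are independent, and its off-diagonal variables satisfy the bound in (ND). The same holds for columns.

**Lemma 2 (block pivots).** *There are $c_0,c_1>0$, with $c_0\le\min(c_1/2,1/4)$, such that the following holds. Let $|A|=k$ and $|B|=n$, with $|i-j|\le w$ on $A\times B$. Condition on all entries outside $A\times B$, and let $Y$ be $X[A,B]$ plus any fixed matrix. If $1\le\ell\le\min(k,c_0n)$, then outside probability $2^ke^{-c_1n(k-\ell+1)}$, some $\ell\times\ell$ minor of $Y$ has modulus at least*
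$$2^{-n}\bigl(c_0\sqrt{n/w}\bigr)^\ell.$$

*Proof.* Fix a row and condition on the others. We claim that it lies within $c_0\sqrt{n/w}$ of a given subspace of dimension at most $c_0n$ with probability at most $e^{-c_1n}$.

Generate each off-diagonal variable of the row by drawing two conditionally independent copies and choosing one with a fair sign. Outside probability $e^{-cn}$, the copies differ by at least $\kappa$ in $l\ge\kappa n/2$ coordinates. Fix the copies, restrict to these coordinates, and translate and rescale each one. For small $c_0$, the event now implies that a uniform vector in $\{\pm1\}^l$ lies within $\sqrt l/4$ of a fixed affine subspace of real dimension at most $2c_0n$.

The cube projects into a ball of radius $\sqrt l$ in that subspace. Taking a $\sqrt l/4$-net of this ball, we cover the offending sign vectors by $9^{2c_0n}$ balls of radius $\sqrt l/2$. Two sign vectors in one such ball differ in at most $l/4$ places, so each ball has probability at most $e^{-l/8}$. Since $n\ge1/c_0$, the claim follows for small $c_0$.

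Now reveal the rows of $Y$ in order. Accept a row if its distance from the span of the accepted rows is at least $c_0\sqrt{n/w}$, and stop after $\ell$ acceptances. Failure requires $k-\ell+1$ rejections, which gives the stated probability. On success, the accepted rows have Gram determinant at least $(c_0^2n/w)^\ell$. The Cauchy–Binet formula gives the minor. ∎

## 3. Proof of Theorem B

Fix $z$ and put $M=X-z$. By Lemma 1 and (1), only the lower bound on $u_X(z)$ remains.

For $|P|=|Q|$, write $\Delta(P,Q)=|\det M[P^c,Q^c]|$. If this is nonzero, then for $A\subset P$ and $B\subset Q$ of equal size,
$$\Delta(P\setminus A,Q\setminus B)=\Delta(P,Q)\,|\det Y[A,B]|,\tag{4}$$
where
$$Y=M[P,Q]-M[P,Q^c]\,M[P^c,Q^c]^{-1}M[P^c,Q].$$
The matrix $Y-X[P,Q]$ does not involve the entries in $P\times Q$.

Fix $\varepsilon,\eta\in(0,1)$ and put $\varphi=\frac12\int\log(1+x^2/\eta^2)\,d\nu_z$. Then $\varphi+\log\eta\ge U(z)$.

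Let $b=\lfloor w/4\rfloor$. Partition $[N]$ into consecutive *cells* $I_1,\dots,I_m$ with sizes in $[b,2b]$. Indices in equal or adjacent cells are within distance $w$. For a small constant $\delta$, put $h=\lceil\delta b\rceil$ and reserve a set $R_s\subset I_s$ of size $10h$ in each cell. Let $R=\bigcup R_s$ and $V=[N]\setminus R$, so that $|R|\le11\delta N$ for large $N$.

We write $P_s=P\cap I_s$ and $M_V=M[V,V]$. For $P,Q\subset V$, we write $\Delta_V(P,Q)=\Delta(P\cup R,Q\cup R)$.

### Step 1. A bound in every gauge

Regard $t\in\mathbb R^m$ as a function on indices that is constant on cells, and put $B^t_{ij}=e^{t_i-t_j}B_{ij}$.

**Lemma 3.** *If $\delta$ is small enough in terms of $z,\varepsilon,\eta$, then whp, for all $t$,*
$$\Phi(M_V^t)+h\sum_{s<m}|t_{s+1}-t_s|\ge(\varphi-4\varepsilon)N.$$

*Proof.* By Lemma 1, $\Phi_{K_0}(M)\ge(\varphi-\varepsilon/2)N$ whp for some $K_0$. Hence there is $\gamma\in(0,1/10)$ such that, whp, every principal submatrix $B$ omitting at most $4\gamma N$ indices satisfies
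$$\Phi(B)\ge(\varphi-\varepsilon)N.\tag{5}$$
Take $\delta\le\gamma/11$. We first show that, for some $c'>0$ and all large $N$, uniformly in $t$,
$$\mathbb P\bigl(\Phi(M_V^t)<(\varphi-3\varepsilon)N\bigr)\le e^{-c'N}.\tag{6}$$
Put $v_{ij}=S_{ij}e^{2(t_i-t_j)}$ for $i\ne j$, and $v_{ii}=0$. Let $\Lambda$ be a large constant, chosen in Case 2.

*Case 1: some $J\subset V$ with $|J|\le3\gamma N$ satisfies $\sum_{j\in V\setminus J}v_{ij}\le\Lambda$ for all $i\in V\setminus J$.*

Let $B$ be the principal submatrix of $M$ on $V\setminus J$. By Cauchy–Binet,
$$e^{2\Phi(B^t)}=\sum_{|I|=|I'|}\eta^{-2|I|}\,|\det B[I,I']|^2\exp\Bigl(2\sum_{I}t_i-2\sum_{I'}t_i\Bigr).\tag{7}$$
So $\Phi(B^t)$ is convex in $t$, and $\Phi(B^t)+\Phi(B^{-t})\ge2\Phi(B)$. The two summands have the same law, because $B$ and $B^{\mathsf T}$ do. By (5), $\Phi(B^t)\ge(\varphi-\varepsilon)N$ with probability at least $1/2-o(1)$.

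Moreover, $\mathbb E\|B^t\|_{\rm HS}^2\le(\Lambda+1+|z|^2)N$. For a large constant $K$, (2) and Markov's inequality give $\Phi_K(B^t)\ge(\varphi-2\varepsilon)N$ with probability at least $1/3$. Now (3) yields (6).

*Case 2: there is no such $J$.*

We reveal $\lfloor\gamma N\rfloor$ rows of $M_V^t$ adaptively. Let $H$ be the span of the rows revealed so far, and let $\Pi$ be the projection onto $H^\perp$. Let $J$ consist of the revealed indices and all $j$ with $\|\Pi e_j\|^2<1/2$. Then $|J|\le3\gamma N$, so some unrevealed row $i$ has $\sum_jv_{ij}\|\Pi e_j\|^2\ge\Lambda/2$. Reveal that row next.

With conditional probability at least $c$, its squared distance from $H$ is at least $c\Lambda$. To see this, condition on all other rows and on the diagonal entry, and take an independent copy of the row. The projected difference is
$$\sum_j(\xi_{ij}-\xi_{ij}')\sqrt{v_{ij}}\,\Pi e_j.$$
By (ND), with probability at least $\kappa/2$ the squared norms of the summands total at least $\kappa^3\Lambda/4$. The summands are independent and symmetric. Inserting random signs and applying the Paley–Zygmund inequality shows that the difference has squared norm at least $c\Lambda$ with probability at least $c$. The triangle inequality gives the assertion.

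A row at distance $d$ from $H$ increases $\Phi$ of the revealed submatrix by at least $\frac12\log(1+d^2/\eta^2)$. So $\Phi(M_V^t)\ge c\gamma N\log(1+c\Lambda)$ outside probability $e^{-c\gamma N}$. For large $\Lambda$ this proves (6).

*Uniformity in $t$.* Since $\Phi\ge0$, we need only consider $t$ with $\sum|t_{s+1}-t_s|\le\varphi N/h\le2\varphi m/\delta$. Normalize $t_1=0$ and round each coordinate to $\varepsilon\mathbb Z$. By (7), this changes $\Phi$ by at most $\varepsilon N$. The rounded increments have total absolute value $O(m)$, so there are $e^{O(m)}=e^{o(N)}$ rounded vectors. A union bound using (6) finishes the proof. ∎

### Step 2. Balanced minors

Call a pair $P,Q\subset V$ *balanced* if $|P|=|Q|$ and
$$\Bigl|\sum_{s'\le s}(|P_{s'}|-|Q_{s'}|)\Bigr|\le h\quad\text{for every }s.$$

We use Gurvits's theorem [G]. Let $q$ be homogeneous of degree $n$ in $n$ variables, with nonnegative coefficients, and nonzero whenever all variables have positive real part. Then
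$$[y_1\cdots y_n]\,q\ \ge\ \frac{n!}{n^n}\,\inf_{y>0}\frac{q(y)}{y_1\cdots y_n}.$$
Suppose $p$ has the same properties in $m$ variables, and $\alpha_1,\dots,\alpha_m$ are positive integers with sum $n$. Substitute for $x_s$ the mean of $\alpha_s$ new variables. The arithmetic–geometric mean inequality and $n!/n^n\ge e^{-n}$ give
$$[x^\alpha]\,p\ \ge\ \prod_s\frac{\alpha_s^{\alpha_s}e^{-\alpha_s}}{\alpha_s!}\ \inf_{x>0}\frac{p(x)}{x^\alpha}.\tag{8}$$

Let $D_x$ be the diagonal matrix on $V$ equal to $x_s$ on $V_s$. Take
$$p(x)=\det(\eta^2D_x+M_V^*D_xM_V)\prod_{s<m}(x_s+x_{s+1})^{2h},\qquad x^\alpha=\det D_x\prod_{s<m}(x_sx_{s+1})^h.$$
When all $\operatorname{Re}x_s>0$, the matrix has positive definite Hermitian part, so $p(x)\neq0$. At $x=e^{2t}$, Lemma 3 gives
$$\frac{p(x)}{x^\alpha}=\eta^{2|V|}e^{2\Phi(M_V^t)}\prod_{s<m}\bigl(2\cosh(t_{s+1}-t_s)\bigr)^{2h}\ge e^{2N(U(z)-4\varepsilon)}.$$
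Each factor in the product in (8) is at least $1/(e\sqrt w)$, so that product is $e^{-o(N)}$.

On the other hand, Cauchy–Binet gives
$$\frac{\det(\eta^2D_x+M_V^*D_xM_V)}{\det D_x}=\sum_{|P|=|Q|}\eta^{2|P|}\Delta_V(P,Q)^2\prod_sx_s^{|Q_s|-|P_s|}.$$
Only balanced pairs contribute to $[x^\alpha]p$. Each does so with a single product of binomial coefficients, which is at most $4^{hm}$. Therefore, whp,
$$\sum_{\rm balanced}\eta^{2|P|}\Delta_V(P,Q)^2\ge e^{2N(U(z)-4\varepsilon-C\delta)}.\tag{9}$$

### Step 3. Few missing indices in every cell

For a small constant $\theta=\theta(\kappa,a)\le1/2$, put
$$g(P)=\prod_s|P_s|!\,(\theta/b)^{|P_s|}\le1.$$
Let $(P,Q)$ maximize $g(P)\Delta_V(P,Q)$ over balanced pairs, breaking ties by a fixed order. Since $\sum_kx^{3k}/k!^3\le e^{3x}$,
$$\sum_{P',Q'\subset V}\frac{\eta^{|P'|+|Q'|}}{g(P')^2}\le e^{\eta N}\Bigl(\sum_k\frac{(2\eta b^3/\theta^2)^k}{k!^3}\Bigr)^m\le e^{C\eta^{1/3}N}.$$
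Together with (9), this gives, whp,
$$\Delta_V(P,Q)\ge e^{N(U(z)-4\varepsilon-C\delta-C\eta^{1/3})}.\tag{10}$$

We claim that, whp,
$$|P_s|\le4h\quad\text{and}\quad|Q_s|\le6h\qquad\text{for all }s.\tag{11}$$
Balance gives $\bigl||P_s|-|Q_s|\bigr|\le2h$, so the first bound implies the second.

Fix $s$ and $A,B\subset V_s$ with $k=|A|\ge4h$ and $n=|B|\in[k/2,3k/2]$. Consider the maximizer among balanced pairs with $P_s=A$ and $Q_s=B$, assuming its value is positive. *This restricted maximizer does not depend on the entries in $A\times B$.*

Apply (4) and Lemma 2 with $\ell=\lfloor c_0n\rfloor$. Outside probability $2^ke^{-c_1k^2/4}$, we can restore $\ell$ rows of $A$ and $\ell$ columns of $B$ while multiplying $\Delta_V$ by at least $(ck/b)^\ell$. This preserves balance and multiplies $g$ by at least $(b/(\theta k))^\ell$. If $\theta<c$, the restricted maximizer is therefore not the global one.

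There are at most $m2^{4b}$ choices of $(s,A,B)$, and $m2^{6b}e^{-4c_1h^2}\to0$. This proves (11).

### Step 4. Sweeping the missing indices to the last cell

Condition on the entries in $V\times V$, with (10) and (11) holding. Call the rows $P\cup R$ and columns $Q\cup R$ *free*, and the others *used*. We track the minor on the used rows and columns.

A *move of width $n$* takes a set $A$ of at most $c_0n$ free rows and a set $B$ of $n$ free columns in $R$, all within two adjacent cells. It reveals the entries needed to compute $Y[A,B]$ in (4). By Lemma 2, outside probability $e^{-c_1n/2}$, we can then use all of $A$ and $|A|$ columns of $B$ while multiplying the minor by at least
$$(cn/w)^n.\tag{12}$$
We also allow moves with rows and columns interchanged.

After each move, every revealed entry lies in $V\times V$, in a used row, or in a used column. So the block of the next move is unrevealed, and Lemma 2 applies conditionally on the past.

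Let $k_0=\lfloor(\log w)/10\rfloor$. Set aside a fixed set $T\subset R_m$ of $2k_0$ rows. Also set aside a uniformly random list $T'$ of $2k_0$ distinct columns in $R_m$, independent of $X$. These are available only in the last of the following four stages.

1. In each cell, use the rows $P_s$ against columns of $R_s$, and the columns $Q_s$ against rows of $R_s$. This takes $O(1)$ moves of width $h$ per cell. At least $4h$ rows and $4h$ columns of each $R_s$ remain free.

2. Treat $s=1,\dots,m-1$ in order. While $R_s$ has at least $h$ free rows and $h$ free columns, make a move of width $h$ inside it with $\lfloor c_0h\rfloor$ rows. All earlier cells are exhausted, so the difference between the numbers of free rows and free columns in $R_s$ is $\sum_{s'\le s}(|P_{s'}|-|Q_{s'}|)$. By balance, fewer than $2h$ of each remain. Use them against $R_{s+1}$, in $O(1)$ moves of width $h$.

3. Now $R_m$ has $n$ free rows outside $T$ and $n$ free columns outside $T'$, for some $n\le10h$. While $n>k_0$, make a move of width $n$ with $\lfloor c_0n\rfloor$ rows, and update $n$.

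4. Use the remaining rows outside $T$ against $T'$, and the remaining columns outside $T'$ against $T$. This takes $O(1)$ moves of width $k_0$.

The widths in stage 3 decrease geometrically. The total failure probability is therefore at most $Cme^{-c_1h/2}+Ce^{-c_1k_0/2}$, which tends to zero because $h\gg\log N$. By (12), the total loss in the logarithm of the minor is at most $C\delta\log(1/\delta)N+o(N)$.

Thus, whp, there are $P^*\subset T$ and $Q^*\subset T'$ with
$$N^{-1}\log\Delta(P^*,Q^*)\ge U(z)-4\varepsilon-C\eta^{1/3}-C\delta\log(1/\delta).\tag{13}$$

### Step 5. The last rows and columns

Drop all conditioning. We claim that, whp,
$$\Delta(P,Q)\ge cw^{-1/2}\,\Delta(P\cup\{p\},Q\cup\{q\})\tag{14}$$
for all $P\subset T$ and $Q\subset T'$ of equal size, all $p\in T\setminus P$, and all $q\in T'\setminus Q$.

Fix $P$, $p$, and the positions of $Q$ and $q$ in the list $T'$. Condition on $Q$ and on all rows except $p$. Expansion along row $p$ gives
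$$\Delta(P,Q)=\Bigl|\sum_{j\notin Q}v_jM_{pj}\Bigr|,\qquad |v_j|=\Delta(P\cup\{p\},Q\cup\{j\}),$$
where the $v_j$ are now fixed. Order $R_m\setminus(Q\cup\{p\})$ by decreasing $|v_j|$.

Suppose $q$ has rank $l$ and $v_q\neq0$. Generate the row using two copies and random signs, as in Lemma 2. Outside probability $e^{-cl}$, at least $cl$ signs have coefficients of modulus at least $cw^{-1/2}|v_q|$. Erdős's Littlewood–Offord inequality [E] states that a random signed sum of $n$ reals of modulus at least $1$ lies in a given open interval of length $2$ with probability $O(n^{-1/2})$. Applied to real or imaginary parts, it shows that (14) fails with probability $O(l^{-1/2})$.

The column $q$ is uniform on at least $9h$ indices and is independent of row $p$. Averaging over $q$, including the possibility $q=p$, gives failure probability $O(h^{-1/2})$. There are at most $4^{2k_0}(2k_0)^2\le w^{0.3}$ choices to consider for large $w$. The claim follows.

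Iterating (14) gives
$$|\det M|\ge(cw^{-1/2})^{2k_0}\Delta(P^*,Q^*)=e^{-o(N)}\Delta(P^*,Q^*).$$
In (13), $\varepsilon$ and $\eta$, and then $\delta$, can be taken arbitrarily small. Theorem B follows. ∎

## 4. Proof of Theorem A

Now the entries are independent and $\rho=0$. Constants may depend on the law of $\xi$ and on $\mathbb D$, and $W$ is large.

Let $X_n$ be the nonperiodic version of either model on $nW$ indices. We call it a *chain of $n$ blocks*. It is block tridiagonal with $W\times W$ blocks. The diagonal blocks $A_j$ are full i.i.d. matrices. The blocks $B_j^+$ and $B_j^-$, in positions $(j,j+1)$ and $(j+1,j)$, are full in the block model and triangular in the scalar model. In both models their diagonal entries are random.

Define the deficit
$$Y_n=\int_{\mathbb D}\bigl(nWU(z)-\log|\det(X_n-z)|\bigr)_+\,dz,\qquad f(n)=\mathbb EY_n.$$
We will prove that
$$\sup_{n\ge W}\frac{f(n)}{nW}\longrightarrow0\qquad\text{as }W\to\infty.\tag{15}$$
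Theorem B applies, with $w=W$, along any sequence with $W\le n\le4W$. Together with (1), it gives (15) on this range.

By (1) and Cauchy–Schwarz, a set of $\mathbb P\otimes dz$-measure $q$ contributes at most $CnW\sqrt q$ to $f(n)$. We use this to bound the cost of a failed gluing.

### 4.1 Gluing across one block

**Lemma 4.** *Let $\Xi$ be a $k\times k$ matrix of independent copies of $\xi$. For every deterministic matrix $B$,*
$$\mathbb P\bigl(|\det(\Xi+B)|\le k^{-Ck}\bigr)\le Ck^{-60},$$
*where $C$ does not depend on $B$.*

*Proof.* We use Fourier comparison with a lazy variable, as in [KKS] and [TV1, §4]. Let $\xi'$ be an independent copy of $\xi$. Let $\zeta$ equal $\xi-\xi'$ or $0$, each with probability $1/2$. If $\psi$ is the characteristic function of $\xi$, then that of $\zeta$ is $(1+|\psi|^2)/2\ge|\psi|$. The Gaussian has a positive Fourier transform, so for all complex $v_j$,
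$$\mathbb E\,e^{-|v_0+\sum\xi_jv_j|^2}\le\mathbb E\,e^{-|\sum\zeta_jv_j|^2}.$$
The determinant is linear in each row. Applying this inequality row by row gives
$$\mathbb E\,e^{-|\det(\Xi+B)|^2/\tau^2}\le\mathbb E\,e^{-|\det Z|^2/\tau^2},$$
where $Z$ has i.i.d. entries distributed as $\zeta$.

By [TV1, Theorem 2.1], for i.i.d. entries of finite nonzero variance there is $C'$ such that the least singular value of $Z$ is at least $k^{-C'}$ outside probability $O(k^{-60})$. Take $\tau=k^{-(C'+1)k}$. ∎

For $n>4W$, remove a middle block, leaving chains of $n'$ and $n''$ blocks. Their determinants are nonzero for almost every $z$. Apply Lemma 4 to the Schur complement on the removed block. This gives
$$f(n)\le f(n')+f(n'')+CW\log W+CnW\cdot W^{-30}.\tag{16}$$
This estimate can be iterated over $O(W^{20})$ scales. To go further, we need an error that decreases with $n$.

### 4.2 Gluing across a long stretch

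Generate each $\xi_{ij}$ by tossing a fair coin between two independent copies $\xi',\xi''$. Fix $L$ such that the event
$$|\xi'|\le L,\qquad|\xi''|\le L,\qquad|\xi'-\xi''|\ge1/L\tag{17}$$
has positive probability.

Consider a stretch $J$ of $m$ consecutive blocks, with principal submatrix $X_J$. Its *frame* consists of all pairs $(\xi',\xi'')$ for the random entries of $X_J$, together with the coins of its off-diagonal blocks. The frame is *good* if all its pairs satisfy (17) and all its off-diagonal blocks satisfy $|\det B_j^\pm|\ge W^{-W}$.

Under (17), the two candidate values of a normalized entry have modulus at most $1$ and differ by at least $2/W$. So, for any $u,v\in\mathbb C$,
$$\text{at least one candidate }x\text{ satisfies }|ux+v|\ge|u|/W.\tag{18}$$
Applying (18) to successive leading minors gives $|\det B_j^\pm|\ge W^{-W}$ with conditional probability at least $2^{-W}$. Hence
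$$\beta:=\mathbb P(\text{the frame is good})\ge e^{-CmW^2}.\tag{19}$$

Fix a good frame. The remaining randomness is the uniform vector $\omega\in\{0,1\}^{mW^2}$ of coins in the diagonal blocks. For every $\omega$, we have $\|X_J\|\le3W$.

Let $F_\omega(z)\in\mathbb C^D$ list the minors of $X_J-z$ obtained by deleting equally many rows and columns from the first block, and equally many from the last block. Here $D\le16^W$. Dot products below are bilinear.

**Proposition 5.** *Let $r\ge1$ and $m=6rW^7$. For each good frame there is a set of area at most $(3/4)^r$ such that, for all $|z|\le W$ outside it and all unit vectors $y$,*
$$\mathbb P_\omega\bigl(|y\cdot F_\omega(z)|\le\exp(-m^2e^{6W})\bigr)\le2(3/4)^r.$$

The proof needs two lemmas. For a $W\times W$ matrix $G$, let $\mathfrak m(G)$ be the vector of all its square minors, including the empty minor $1$. It has at most $4^W$ coordinates. Call a quantity *moderate* if it is at most $\exp(CW^2\log W)$. A bounded product of moderate quantities is at most $\Lambda:=e^{W^3}$.

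**Lemma 6.** *For every unit vector $y$ and every diagonal block $A=A_j$,*
$$\mathbb P_\omega\bigl(|y\cdot\mathfrak m(A)|\ge e^{-CW^2\log W}\bigr)\ge1/4.$$

*Proof.* Write $g=\sum y_{PQ}\det A[P,Q]$. Let $g_{PQ}$ be its derivative with respect to the entries of a perfect matching between $P$ and $Q$. By Laplace expansion, this is independent of the matching up to sign, and
$$g_{PQ}=\sum_{P'\supset P,\ Q'\supset Q}\pm\,y_{P'Q'}\det A[P'\setminus P,Q'\setminus Q].$$

Choose $(P,Q)$ maximizing $|y_{PQ}|\Theta^{|P|}$, where $\Theta=2(4W)^W$. Every minor of $A$ has modulus at most $W^W$. So, for every $\omega$,
$$|g_{PQ}|\ge|y_{PQ}|/2\ge2^{-W-1}\Theta^{-W}.$$

Fix $p\in P$. For each $q\in Q$, the quantity $g_{P\setminus p,Q\setminus q}$ equals $\pm A_{pq}g_{PQ}$ plus terms involving no entry of $P\times Q$. Reveal all entries outside $P\times Q$, and then row $p$. By (18), with probability at least $1-2^{-|Q|}$, some $q$ satisfies $|g_{P\setminus p,Q\setminus q}|\ge|g_{PQ}|/W$.

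The entries in $(P\setminus p)\times(Q\setminus q)$ are still unrevealed, so we can iterate. We reach $g_{\emptyset\emptyset}=g$ with probability at least $\prod_{k\ge1}(1-2^{-k})>1/4$. ∎

Put $z_0=10W$. For $j\le m/2$, let $G_j$ be the top left block of $(X_{[j,m/2]}-z_0)^{-1}$, where $X_{[j,m/2]}$ is the part of the stretch from block $j$ to block $m/2$.

**Lemma 7.** *For every unit vector $y$,*
$$\mathbb P_\omega\bigl(|y\cdot\mathfrak m(G_1)|<e^{-rW^7}\bigr)\le(3/4)^r.$$

*Proof.* We have $\|G_j\|\le1/(7W)$. For $j<m/2$,
$$H_j:=G_j^{-1}=A_j-z_0-B_j^+G_{j+1}B_j^-,\qquad1\le|\det H_j|\le(12W)^W.$$

By Cauchy–Binet, $\mathfrak m(B_j^+GB_j^-)$ is a linear function of $\mathfrak m(G)$. By Laplace expansion, so is $\mathfrak m(E\pm G)$ for fixed $E$. For a good frame and $\|E\|\le12W$, these linear maps are invertible, and they and their inverses have moderate norms. By Jacobi's identity, $\det H\cdot\mathfrak m(H^{-1})$ is a fixed signed permutation of $\mathfrak m(H)$. Consequently,
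$$\det H_j\cdot\mathfrak m(G_j)=T_j\,\mathfrak m(G_{j+1})=T_j'\,\mathfrak m(A_j).$$
Here $T_j$ depends only on $A_j$, and $T_j'$ depends only on $G_{j+1}$. Both matrices and their inverses have moderate norms.

Define $y_1=y$ and $y_{j+1}=T_j^{\mathsf T}y_j/\|T_j^{\mathsf T}y_j\|$. Put $\theta_j=|y_j\cdot\mathfrak m(G_j)|$. Then $y_j$ depends only on $A_1,\dots,A_{j-1}$, and
$$\theta_j\ge\theta_{j+1}/\Lambda.$$
Given all blocks except $A_j$, Lemma 6 shows that $\theta_j\ge3/\Lambda$ with probability at least $1/4$.

Let $t=W^4$. Define $\tilde\theta_j$ like $\theta_j$, but with $G_j$ computed from blocks $j,\dots,j+t-1$ only. The two Neumann series agree in their first $t$ terms, and $\|X_J\|/z_0<1/e$. So the two resolvent blocks differ by at most $e^{-t}$, and $|\tilde\theta_j-\theta_j|\le1/\Lambda$.

The event $\{\tilde\theta_j\ge2/\Lambda\}$ is determined by $A_1,\dots,A_{j+t-1}$. Given $A_1,\dots,A_{j-1}$, it has probability at least $1/4$. Test it at $j=1,1+t,\dots,1+(r-1)t$. Outside probability $(3/4)^r$, one test succeeds. Then $\theta_j\ge1/\Lambda$, and so $\theta_1\ge\Lambda^{-rt}=e^{-rW^7}$. ∎

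*Proof of Proposition 5.* We first work at $z_0$. Let $G'$ be the bottom right resolvent block of the second half of the stretch. It is independent of $G_1$, and it satisfies Lemma 7 by reversing the order of the blocks.

By the Neumann series, the first and last diagonal blocks of $(X_J-z_0)^{-1}$ are within $e^{-m/2}$ of $G_1$ and $G'$. The two corner blocks joining them have norm at most $e^{-m/2}$. By Jacobi's identity, up to a fixed signed permutation,
$$\frac{F_\omega(z_0)}{\det(X_J-z_0)}=\mathfrak m(G_1)\otimes\mathfrak m(G')+O(\Lambda e^{-m/2}).$$

View a unit vector $y$ as a square matrix. One of its rows has norm at least $2^{-W}$. Apply Lemma 7 first to $G'$ and then to $G_1$. Outside probability $2(3/4)^r$, the pairing of $y$ with the main term has modulus at least $2^{-W}e^{-2rW^7}$. Since $m/2=3rW^7$ and $|\det(X_J-z_0)|\ge1$, we obtain
$$\mathbb P_\omega\bigl(|y\cdot F_\omega(z_0)|<e^{-m}\bigr)\le2(3/4)^r\quad\text{for every unit }y.\tag{20}$$

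We now transfer this estimate to other $z$. For each $D$-tuple of configurations, consider
$$\Psi(z)=\det\bigl(F_{\omega_1}(z),\dots,F_{\omega_D}(z)\bigr),$$
a polynomial of degree at most $DmW$. There are $1/\tau$ tuples, where $\tau=2^{-DmW^2}$. Keep those with $|\Psi(z_0)|\ge e^{-mD}$.

Let the exceptional set be the union of the discs of radius $\tau$ around the roots of the kept polynomials. Its area is at most $\pi DmW\tau\le(3/4)^r$. If $|z|\le W$ lies outside it, each such root $\lambda$ satisfies $|z-\lambda|/|z_0-\lambda|\ge\tau/(12W)$. So every kept tuple satisfies
$$|\Psi(z)|\ge\exp(-CD^2m^2W^3).\tag{21}$$

Suppose that, for such a $z$ and some unit $y$, the set
$$\Omega=\{\omega:|y\cdot F_\omega(z)|\le\exp(-m^2e^{6W})\}$$
has probability greater than $2(3/4)^r$. By (20), we can successively choose $\omega_1,\dots,\omega_D\in\Omega$ so that each $F_{\omega_i}(z_0)$ has distance at least $e^{-m}$ from the span of its predecessors. This tuple is kept.

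At $z$, however, its matrix has a singular value at most $\sqrt D\exp(-m^2e^{6W})$. All its singular values are at most $D(4W)^{mW}$. Since $D^2\le256^W$ and $256<e^6$, this contradicts (21). ∎

### 4.3 Summing over scales

Suppose $\log n\ge W^{20}$. Take $r=\lceil(\log n)^{1/3}\rceil$ and $m=6rW^7$. Then $mW^2\le C(\log n)^{4/5}$. By (19), both $1/\beta$ and $m^2e^{6W}$ are $n^{o(1)}$.

Place $K=\lfloor n/(4m)\rfloor$ disjoint stretches in the middle third of the chain. Let $Z$ count those with good frames, so that $Z$ is binomial with parameters $K$ and $\beta$. By (1), $\|Y_n\|_{L^2}\le CnW$. Cauchy–Schwarz gives
$$f(n)\le\mathbb E\Bigl[Y_n\frac Z{K\beta}\Bigr]+\frac{CnW}{\sqrt{K\beta}}=\frac1K\sum_J\mathbb E[Y_n\mid J\text{ good}]+\frac{CnW}{\sqrt{K\beta}}.\tag{22}$$

Condition on one stretch $J$ being good. The chains $X'$ and $X''$ on its two sides, with $n'$ and $n''$ blocks, retain their original laws. For almost every $z$,
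$$\det(X_n-z)=\det(X'-z)\,\det(X''-z)\,\det\bigl(X_J-z-(\Sigma'\oplus0\oplus\Sigma'')\bigr).$$
The $W\times W$ matrices $\Sigma',\Sigma''$ do not depend on $\omega$. Expanding in their minors writes the last determinant as $y\cdot F_\omega(z)$. One coordinate of $y$ equals $1$, so $\|y\|\ge1$.

By Proposition 5, this determinant has modulus at least $\exp(-m^2e^{6W})$ outside a set of conditional $\mathbb P\otimes dz$-measure $C(3/4)^r$. By (17), the conditional expectation of $\|X_n\|_{\rm HS}^2$ is still $O(nW)$, so (1) bounds the contribution of that set. Hence
$$\mathbb E[Y_n\mid J\text{ good}]\le f(n')+f(n'')+Cm^2e^{6W}+CnW(3/4)^{r/2}.$$
Combining this with (22), for some $J$ we have
$$f(n)\le f(n')+f(n'')+CnW(\log n)^{-2}.\tag{23}$$

In both (16) and (23), $n'+n''\le n$ and $W\le n',n''\le2n/3$. Put
$$x_k=4W(3/2)^k,\qquad e_k=\max_{W\le n\le x_k}\frac{f(n)}{nW}.$$
For $x_k<n\le x_{k+1}$, use (16) if $\log n<W^{20}$, and (23) otherwise. This gives
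$$\frac{f(n)}{nW}\le e_k+C\begin{cases}(\log W)/n+W^{-30},&\log n<W^{20},\\(\log n)^{-2},&\log n\ge W^{20}.\end{cases}$$
The first case occurs for $O(W^{20})$ values of $k$. The errors in the second case sum to $O(W^{-20})$. Therefore
$$\sup_ke_k\le e_0+C(\log W)/W+CW^{-10}.$$
We already know that $e_0\to0$. This proves (15).

### 4.4 Closing the ring

Along the subsequence where $N\le W^3$, Theorem B applies directly.

Otherwise, put $n=\lfloor N/W\rfloor-1\ge W$. The first $nW$ indices form a chain $X_n$. Split the remaining indices into two nearly equal intervals. Each has length between $W/3$ and $W$, and each carries a full i.i.d. block.

Add the two intervals one at a time, applying Lemma 4 to the Schur complements. For almost every $z$, outside probability $O(W^{-60})$, the logarithm of the modulus of the determinant decreases by at most $CW\log W=o(N)$.

By (15), $(U-u_X)_+\to0$ in $\mathbb P\otimes dz$-measure on $\mathbb D$. Lemma 1 gives the same for $(u_X-U)_+$. Theorem A now follows from (1). ∎
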